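\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}

\def\RR{{\mathbb R}}
\def\DD{{\mathbb D}}
\def\Sone{{\mathbb S}^1}
\def\ga{{\mathfrak a}}
\def\FF{{\mathcal F}}
\def\eps{\varepsilon}
\def\vd{\vec d}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Minimal submanifolds of dimension at least\\ the rank satisfy a Morse lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Morse lemma for minimal submanifolds of higher rank spaces, and use it to solve asymptotic Plateau problems on the Furstenberg boundary. In rank two, $G_2$ included, every positive quasicircle bounds a quasi-isometric minimal disk. In all dimensions, the graph of a quasi-isometric map between pinched Hadamard manifolds is at finite Hausdorff distance from an area-minimizing cycle mod $2$.
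\end{abstract}

\section{Introduction}

\subsection{Main results}

In the whole paper $Y$ is a pinched Hadamard manifold. The space $X$ is either a symmetric space of non-compact type and rank $r$, or a product of $r$ pinched Hadamard manifolds. In both cases we call $r$ the rank of $X$.

\begin{theo}\label{th morse}
Let $f:Y\to X$ be a regular map in general position. For every $R\geq0$ there is $R'$ such that any compact minimal variety of dimension $n\geq r$ whose boundary lies within distance $R$ of $f(Y)$ lies within distance $R'$ of $f(Y)$. This also holds for non-compact minimal varieties on which the distance to $f(Y)$ is bounded.
\end{theo}

\begin{theo}\label{th plateau}
Let $f:Y\to X$ be a regular map in general position, and assume that $n:=\dim Y\geq r$.

$a)$ There is an area-minimizing $n$-cycle mod $2$ in $X$ whose support is at finite Hausdorff distance from $f(Y)$.

$b)$ If $Y$ is the hyperbolic disk $\DD$, there is a weakly conformal harmonic map $h:\DD\to X$ within bounded distance of $f\circ g$, for some quasi-isometry $g$ of $\DD$. In particular $h$ is quasi-isometric.
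\end{theo}

A {\it pinched Hadamard manifold} is complete, simply connected, of dimension at least $2$, and has sectional curvature between two negative constants.

Two points $p,q$ of $X$ have a vector-valued distance $\vd(p,q)$, which lies in the closed Weyl chamber $\ga^+\subset\RR^r$. A map $f:Y\to X$ is {\it regular} if there is $c\geq1$ such that, for all $x,x'\in Y$ and all simple roots $\alpha$,
$$
d(fx,fx')\leq c\,d(x,x')+c
\quad\mbox{and}\quad
\alpha(\vd(fx,fx'))\geq c^{-1}d(x,x')-c .
$$
When $X$ is a product, this says that the $r$ components of $f$ are quasi-isometric maps. A regular map has a boundary map $\partial f:\partial_\infty Y\to\FF$, with values in the Furstenberg boundary $\FF$ of $X$. The elements of $\FF$ are called {\it flags}.

When $X=G/K$ is symmetric, with base point $o$, a {\it blow-up} of the set $\Lambda=\partial f(\partial_\infty Y)$ is a Hausdorff limit of sets $g_k\Lambda$, where $g_k\in G$ and $g_k^{-1}o\in f(Y)$. We say that $f$ is {\it in general position} if, for each blow-up $\Lambda'$ and each flag $\eta$, all but finitely many points of $\Lambda'$ are opposite to $\eta$. When $X$ is a product no such condition is needed, and every regular map is declared to be in general position.

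A closed set $S$ is a {\it minimal variety} of dimension $n$, with boundary in the closed set $Z$, if $S\setminus Z$ is the support of an $n$-dimensional varifold which is stationary in $X\setminus Z$. Minimal submanifolds, branched minimal surfaces and supports of area-minimizing chains are examples.

Here are two special cases. Positive quasicircles, whose definition is recalled in Chapter \ref{sec positive}, play for a split group the role that quasi-symmetric homeomorphisms play for ${\rm PSL}(2,\RR)$.

\begin{cor}\label{cor positive}
Let $G$ be a split real semisimple Lie group of rank two. Every positive quasicircle in $\FF$ is, up to a quasi-symmetric reparametrization, the boundary map of a weakly conformal harmonic regular map $\DD\to G/K$.
\end{cor}

\begin{cor}\label{cor graph}
Let $F:X_1\to X_2$ be a quasi-isometric map between pinched Hadamard manifolds. The graph of $F$ is at finite Hausdorff distance from an area-minimizing cycle mod $2$ of $X_1\times X_2$, of dimension $\dim X_1$.
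\end{cor}

Corollary \ref{cor graph} is Theorem \ref{th plateau}.$a$ for the map $f=({\rm Id},F)$. By \cite{Fed70}, the cycles we obtain are smooth minimal submanifolds outside a closed set of codimension at least two.

\subsection{A few comments}

A quasi-isometric map can be straightened into a harmonic map. This is due to Markovic \cite{Mar} for the disk, to Benoist and Hulin \cite{BH21} for pinched Hadamard manifolds, and to Riestenberg and Smillie \cite{RS} for higher rank targets under a stability assumption. Theorem \ref{th plateau} straightens the image instead of the map. Our starting point was the theorem of Benoist and Hulin \cite{BH22} that harmonic quasi-isometries between pinched Hadamard surfaces are quasi-conformal diffeomorphisms. It implies that, in a product of two such surfaces, the disk of Theorem \ref{th plateau}.$b$ is the graph of a diffeomorphism. Existence in variable curvature is recorded as open, even in this case, by Sagman and \v Sari\'c \cite{SS}.

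In rank one, the asymptotic Plateau problem goes back to Anderson \cite{And82,And83}; see also Bangert and Lang \cite{BL}. There, minimal varieties are confined by convex hulls. This tool is lost in higher rank: by Kleiner--Leeb \cite{KLe} and Quint \cite{Qui}, a Zariski dense discrete subgroup of a higher rank simple group acts cocompactly on a convex set only if it is a lattice. Theorem \ref{th morse} is a substitute. For example it applies to the image $\Gamma$ of a Hitchin representation, in any rank, and shows that one compact subset of $\Gamma\backslash X$ contains all the closed minimal submanifolds of dimension at least $r$.

Kleiner and Lang \cite{KLa} proved a Morse lemma, and solved an asymptotic Plateau problem, for cycles whose dimension equals the rank and whose volume growth is Euclidean. Their model is a flat. Ours is a hyperbolic space, and the growth is exponential.

Corollary \ref{cor positive} was known for three of the four types of groups, each time through a special geometry which also gives uniqueness. Bonsante and Schlenker \cite{BS} use anti-de Sitter space for ${\rm PSL}(2,\RR)^2$, Benoist and Hulin \cite{BH14} use the affine spheres of Cheng and Yau for ${\rm SL}(3,\RR)$, and Labourie and Toulisse \cite{LT} use pseudo-hyperbolic spaces for ${\rm SO}(2,n)$. Sagman \cite{Sag} points out that $G_2$ is the missing case. Curves which are invariant under a closed surface group were treated by Labourie \cite{Lab08,Lab17}.

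The general position assumption cannot be dropped. The symmetric space of ${\rm SL}(3,\RR)$ contains a totally geodesic $\DD\times\RR$, and the map $f(x)=(x,s\,d(0,x))$ is regular for $s>0$ small. The totally geodesic disks $B(0,\rho)\times\{s\rho\}$ have their boundary on $f(\DD)$, while their centers are arbitrarily far from $f(\DD)$. Theorem \ref{th plateau}.$b$ fails too. Indeed the Busemann function of the ray $\{0\}\times\RR_+$ would give a subharmonic function on $\DD$ tending to $-\infty$ at infinity.

We do not know whether the assumption $n\geq r$ can be weakened to $n\geq2$, so that the existence of minimal disks in rank at least three is not settled here. We claim no uniqueness, and we do not exclude branch points.

\subsection{Structure of the paper}

Chapter \ref{sec background} collects the facts we need on Weyl cones, regular maps and minimal varieties.

In Chapter \ref{sec barrier} we deduce Theorem \ref{th morse} from two properties of the distance to $f(Y)$, by applying the maximum principle to a smoothing of this distance.

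The first property, proven in Chapter \ref{sec critical}, is that this distance has no critical point far from $f(Y)$. The second one, proven in Chapter \ref{sec few}, is that it is locally computed by a subexponential number of points of $f(Y)$.

Chapter \ref{sec plateau} contains the proof of Theorem \ref{th plateau}, and Chapter \ref{sec positive} that of Corollary \ref{cor positive}.

The main external input for Theorem \ref{th morse} is the Morse lemma for regular quasi-geodesics of Kapovich, Leeb and Porti \cite{KLP}.

\section{Background}\label{sec background}
\begin{quote}
We fix the notation, in a way that covers both kinds of spaces $X$.
\end{quote}

\subsection{Flats and Weyl cones}

When $X$ is symmetric, $\ga\simeq\RR^r$ is a Cartan subspace, $\vd$ is given by the Cartan projection, and $\FF$ is the set of Weyl chambers at infinity. The {\it Weyl cone} $V(p,\eta)$ is the union of the rays from $p$ to the chamber $\eta$.

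When $X=X_1\times\dots\times X_r$, we set $\ga^+=\RR_+^r$. The simple roots are the coordinates, $\vd$ lists the distances in the factors, and $\FF=\prod\partial_\infty X_i$. Two flags are opposite if all their coordinates differ. Flats are products of geodesic lines, and Weyl cones are products of rays. We scale $X$ so that the factors have curvature at most $-1$.

The following facts are standard in both cases.

-- One has $|\vd|=d$, and $\vd$ is $1$-Lipschitz in each variable. The map $\log_p:X\to T_pX$, inverse of the exponential map, is $1$-Lipschitz.

-- For each $p$, the cones $V(p,\eta)$ cover $X$. The Hausdorff distance between $V(p,\eta)$ and $V(q,\eta)$ is at most $d(p,q)$.

-- Two opposite flags $\eta,\eta'$ are joined by a unique maximal flat $E$. For $p\in E$, one can identify $T_pE$ with $\ga$ so that $\log_p$ coincides with $\vd(p,\cdot)$ on $V(p,\eta)$, and maps $V(p,\eta')$ onto $-\ga^+$.

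-- Every vector of $\ga^+$ is a non-negative combination of simple roots.

\subsection{Regular maps}

We fix a regular map $f:Y\to X$ and we set $M=f(Y)$. The letter $C$ denotes constants that depend only on $f$ and that may change from line to line.

Our assumptions and conclusions are not affected when $f$ is moved by a bounded amount. By \cite[\S2]{BH21} we may thus assume that $f$ is smooth, with bounded first and second covariant derivatives.

Here is the Morse lemma of Kapovich, Leeb and Porti in the form we will use. For products, it is the classical Morse lemma in each factor.

\begin{prop}\label{prop klp} {\rm\cite{KLP}}
There are a constant $C$ and a continuous map $\partial f:\partial_\infty Y\to\FF$ with the following properties.

$a)$ If $x\in[x_1,x_2]$, then $|\vd(fx_1,fx_2)-\vd(fx_1,fx)-\vd(fx,fx_2)|\leq C$.

$b)$ The image of a ray $[x,\xi)$ lies within distance $C$ of $V(fx,\partial f(\xi))$.

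$c)$ If $\xi\neq\xi'$, the flags $\partial f(\xi)$ and $\partial f(\xi')$ are opposite, and the image of the line $(\xi,\xi')$ lies within distance $C$ of the flat that joins them.
\end{prop}

Write $w\in\ga^+$ as a non-negative combination of simple roots. The sum of the coefficients is comparable to $|w|$. Regularity therefore gives $0<\kappa<1$ such that
\begin{equation}\label{eq acute}
\langle v,w\rangle\geq(\kappa|v|-C)\,|w|
\quad\mbox{for all $v=\vd(fx,fx')$ and all $w\in\ga^+$.}
\end{equation}
Together with Proposition \ref{prop klp}.$a$, this shows that $M$ only makes obtuse angles. More precisely, if $x\in[x_1,x_2]$ and $d_i=d(fx,fx_i)$, then
\begin{equation}\label{eq obtuse}
d(fx_1,fx_2)^2\geq d_1^2+d_2^2+2\kappa\,d_1d_2-C(1+d_1+d_2).
\end{equation}

\subsection{Minimal varieties}

Minimality will enter the proof of Theorem \ref{th morse} only through the following known maximum principle, see \cite{Wh}. We write $\tr_P$ for the trace of a quadratic form on a plane $P$, and $\nabla^P$ for the component of the gradient along $P$.

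\begin{lemma}\label{lem max}
Let $S$ be a minimal variety of dimension $n$ with boundary in $Z$, and let $\Psi$ be a smooth function near a point $y\in S\setminus Z$. If $\Psi|_S$ has a local maximum at $y$, there is an $n$-plane $P\subset T_yX$ such that
$$\nabla^P\Psi=0\quad\mbox{and}\quad\tr_P\Hess\Psi\leq0 .$$
\end{lemma}

\begin{proof}
We first look for a plane satisfying the inequality. Subtracting $d(y,\cdot)^4$ makes the maximum strict. If there is no such plane, then $\tr_P\Hess\Psi>0$ for all the $n$-planes over a small ball $B$ centered at $y$. Choose a smooth non-decreasing function $\chi\geq0$ such that $\chi(\Psi)$ is positive at $y$ and vanishes near $S\cap\partial B$. The divergence along $P$ of the field $\chi(\Psi)\nabla\Psi$ is
$\chi(\Psi)\tr_P\Hess\Psi+\chi'(\Psi)|\nabla^P\Psi|^2$.
It is non-negative on $B$ and positive near $y$, which contradicts stationarity.

Applying this to $e^{k\Psi}$ gives planes $P_k$ with $\tr_{P_k}\Hess\Psi+k|\nabla^{P_k}\Psi|^2\leq0$. We take for $P$ a limit of these planes as $k\to\infty$.
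\end{proof}

\section{A barrier for minimal varieties}\label{sec barrier}
\begin{quote}
We build a barrier from distance functions to points of $M$, and reduce Theorem \ref{th morse} to two statements about $M$ alone.
\end{quote}

\subsection{Construction of the functions $b_p$}

Let $d_p=d(p,\cdot)$. In singular directions, the Hessian of $d_p$ has more than $r$ small eigenvalues. We correct this with a second convex function.

\begin{lemma}\label{lem bp}
There are smooth convex functions $b_p:X\to\RR$, for $p\in X$, such that:

$a)$ One has $0\leq b_p\leq d_p$, and $b_p(y)$ is $1$-Lipschitz both in $y$ and in $p$.

$b)$ For every $\eps>0$ there is $\tau>0$ with the following property. Let $y\neq p$, and let $P\subset T_yX$ be a plane of dimension $n\geq r$ with $\tr_P\Hess(d_p+b_p)\leq\tau$. Then the component of $\nabla d_p(y)$ normal to $P$ has norm at most $\eps$.
\end{lemma}

\begin{proof}
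{\bf First case } $X$ is a product. We set
$b_p(y)=r^{-1/2}\sum_i\log\cosh d(p_i,y_i)$, which satisfies $a)$. Let $E\subset T_yX$ be the $r$-plane spanned by the radial directions of the factors, this direction being arbitrary when $y_i=p_i$. It contains $\nabla d_p$. By Hessian comparison, $\sqrt r\,\Hess b_p\geq\Pi_{E^\perp}$, where $\Pi$ denotes orthogonal projection. Hence $b)$ follows from
$$
\sqrt r\,\tr_P\Hess b_p\;\geq\;n-\tr(\Pi_P\Pi_E)\;\geq\;r-\tr(\Pi_P\Pi_E)
\;=\;\tr_E\Pi_{P^\perp}\;\geq\;|\Pi_{P^\perp}\nabla d_p|^2 .
$$

{\bf Second case } $X$ is symmetric. Fix a $G$-orbit of regular points of the visual boundary, and let $\nu_p$ be the probability measure on this orbit which is invariant under the stabilizer $K_p$ of $p$. Let $B_{\zeta,p}$ be the Busemann function at $\zeta$ that vanishes at $p$. We set
$$b_p(y)=\log\int e^{B_{\zeta,p}(y)}\,d\nu_p(\zeta).$$
The gradient of $b_p$ at $y$ is an average of the unit vectors $\nabla B_{\zeta,p}$. Its Hessian is the same average of the forms $\Hess B_{\zeta,p}$, plus a covariance. Thus $b_p$ is $1$-Lipschitz and convex. Being $K_p$-invariant, it achieves its minimum $0$ at $p$, and it is a $1$-Lipschitz function of $\vd(p,y)$ which does not depend on $p$. This proves $a)$.

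Identify $T_yX$ with the space $\mathfrak p$ of a Cartan decomposition. For $v\in\mathfrak p$, let $J_v$ be the non-negative square root of the Jacobi operator $({\rm ad}\,v)^2$ on $\mathfrak p$. Solving the Jacobi equation gives $\Hess B_{\zeta,p}=J_w$ where $w=\nabla B_{\zeta,p}$, and $\Hess d_p\geq J_v$ where $v=\nabla d_p$. The assumption in $b)$ thus implies that $\tr_PJ_v\leq\tau$, and that $\tr_PJ_w\leq\tau$ for some $w$ in a fixed compact set of regular vectors.

By compactness, it suffices to check that these inequalities with $\tau=0$ force $v\in P$. In that case $P$ centralizes $w$. The centralizer of $w$ in $\mathfrak p$ is a maximal abelian subspace, of dimension $r\leq n$, so it is equal to $P$. Since $v$ also commutes with $P$, it belongs to $P$.
\end{proof}

\subsection{Two properties of the distance to $M$}

The first proposition says that a remote point is never surrounded by its nearest points in $M$. It is proven in Chapter \ref{sec critical}.

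\begin{prop}\label{prop critical}
There is $\eps_0>0$ with the following property. Let $y\in X$ with $D:=d(y,M)\geq1/\eps_0$, and let $\mu$ be a finitely supported probability measure on $M\cap B(y,(1+\eps_0)D)$. Then
$\big|\sum_p\mu(p)\nabla d_p(y)\big|\geq\eps_0$.
\end{prop}

Balls are closed. We now fix $\eps=\min(\kappa,\eps_0)/10$ and set
$$u_p=d_p+\eps\,b_p\quad\mbox{and}\quad U=\inf_{p\in M}u_p .$$
Note that $d(\cdot,M)\leq U\leq(1+\eps)\,d(\cdot,M)$. The second proposition is proven in Chapter \ref{sec few}.

\begin{prop}\label{prop few}
Assume that $f$ is in general position. For every $\beta>0$ there is $C_\beta$ with the following property. If $D:=d(y_0,M)\geq C_\beta$, there is a set $W\subset M$ with at most $e^{\beta D}$ elements such that
$$\min_{p\in W}u_p\leq U+C_\beta\quad\mbox{on the ball }B(y_0,\eps D).$$
\end{prop}

\subsection{Proof of Theorem \ref{th morse} using Propositions \ref{prop critical} and \ref{prop few}}

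Let $S$ be the minimal variety. Pick $y_0\in S$ with $U(y_0)\geq\sup_SU-1$. It is enough to bound $D:=d(y_0,M)$ in terms of $f$ and $R$. We assume that $D$ is large and look for a contradiction.

The function $\rho=(1+d_{y_0}^2)^{1/2}$ is $1$-Lipschitz. Since $X$ has bounded curvature, there is $C_1$, depending only on $X$, such that $4+\tr_P\Hess\rho\leq C_1$ for every plane $P$. With $\tau$ given by Lemma \ref{lem bp}, we set
$$\lambda=\min(\eps,\eps^2\tau/C_1)\quad\mbox{and}\quad\beta=\lambda^2\eps/2 .$$
Let $W$ be given by Proposition \ref{prop few}. The ball $B=B(y_0,\eps D)$ is at distance more than $R$ from $M$. On this ball, the smooth function
$$\Phi=-\frac1\lambda\log\sum_{p\in W}e^{-\lambda u_p}
\qquad\mbox{satisfies}\qquad
U-\lambda\eps D/2\;\leq\;\Phi\;\leq\;U+C_\beta .$$

{\bf First step } We apply the maximum principle.

The function $\Phi-\lambda\rho$ is at least $U(y_0)-\lambda\eps D/2-\lambda$ at $y_0$, and at most $U(y_0)+1+C_\beta-\lambda\eps D$ on $S\cap\partial B$. Its maximum on $S\cap B$ is therefore achieved at a point $y$ interior to $B$. Lemma \ref{lem max} provides an $n$-plane $P\subset T_yX$ such that
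$$|\nabla^P\Phi|\leq\lambda\quad\mbox{and}\quad\tr_P\Hess\Phi\leq(C_1-4)\lambda .$$
Let $\mu$ be the probability measure on $W$ proportional to $e^{-\lambda u_p(y)}$. At the point $y$, one has
$$\nabla\Phi=\sum\mu(p)\nabla u_p\quad\mbox{and}\quad
\Hess\Phi\geq\sum\mu(p)\,\big(\Hess u_p-\lambda\,du_p\otimes du_p\big).$$
Since $|\nabla u_p|\leq2$ and $\Hess u_p\geq\eps\Hess(d_p+b_p)\geq0$, we get
\begin{equation}\label{eq trace}
\sum\mu(p)\,\tr_P\Hess(d_p+b_p)\leq C_1\lambda/\eps\leq\eps\tau .
\end{equation}

{\bf Second step } The vector $v=\sum\mu(p)\nabla d_p(y)$ satisfies $|v|\leq4\eps$.

Its component along $P$ has norm at most $|\nabla^P\Phi|+\eps\leq2\eps$. By \eqref{eq trace}, the assumption of Lemma \ref{lem bp}.$b$ holds for all $p$ outside a set of $\mu$-measure at most $\eps$. Hence the component of $v$ normal to $P$ has norm at most $2\eps$.

{\bf Third step } One has $|v|\geq9\eps$.

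The set of points $p\in W$ with $u_p(y)>U(y)+\eps D$ has $\mu$-measure at most $e^{\beta D-\lambda\eps D+\lambda C_\beta}$, which tends to $0$ as $D\to\infty$. Since $d(y,M)\geq(1-\eps)D$, the other points of $W$ satisfy
$$d_p(y)\leq(1+\eps)\,d(y,M)+\eps D\leq(1+\eps_0)\,d(y,M).$$
We apply Proposition \ref{prop critical} to the normalized restriction of $\mu$ to these points. As $\eps_0\geq10\eps$, this gives $|v|\geq9\eps$ for $D$ large, and contradicts the second step. \hfill$\Box$

\section{Absence of critical points}\label{sec critical}
\begin{quote}
We prove Proposition \ref{prop critical}. If $y$ were surrounded by its nearest points, the obtuse angles of $M$ would produce a nearer one.
\end{quote}

Assume that the proposition fails. We get a sequence of pairs $(y,\mu)$ with $D=d(y,M)\to\infty$, such that $d(y,p)=(1+o(1))D$ on the support of $\mu$ and
\begin{equation}\label{eq balanced}
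\sum\mu(p)\log_yp=o(D).
\end{equation}
We lift $\mu$ to a finitely supported measure on $Y$, still denoted by $\mu$. Its support has diameter $O(D)$.

\subsection{Two nearest points are almost antipodal}

Let $x_*\in Y$ be a minimum of the function $\sum\mu(x)\,d(x,\cdot)$, and let $p_*=fx_*$. This point is within distance $O(D)$ of $y$. Since $\log_y$ is $1$-Lipschitz and $d(y,p_*)\geq D$, Equation \eqref{eq balanced} gives
\begin{equation}\label{eq variance}
\sum\mu(x)\,d(p_*,fx)^2\geq\sum\mu(x)\,|\log_yp_*-\log_yfx|^2\geq(2-o(1))D^2 .
\end{equation}
Let $x_1$ be a point of the support for which $a_1:=d(p_*,fx_1)/D$ is maximal. By \eqref{eq variance}, $x_1\neq x_*$. For a small angle $\theta>0$, let $\mathcal C$ be the set of points $x\neq x_*$ such that $\angle_{x_*}(x,x_1)\leq\theta$. The derivative of $\sum\mu(x)\,d(x,\cdot)$ at $x_*$ in the direction of $x_1$ is non-negative, and is at most $1-\mu(\mathcal C)-\mu(\mathcal C)\cos\theta$. Hence
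$$\mu(\mathcal C)\leq1/(1+\cos\theta).$$
Among the points of the support outside $\mathcal C$, let $x_2$ be one for which $a_2:=d(p_*,fx_2)/D$ is maximal. Since the curvature of $Y$ is pinched, $x_*$ is within a distance $C_\theta$ of the segment $[x_1,x_2]$.

We let $\theta$ tend to $0$ so slowly that $C_\theta=o(D)$. Then $\mu(\mathcal C)\leq1/2+o(1)$ and, as $a_2\leq a_1$, Inequality \eqref{eq variance} yields $a_1^2+a_2^2\geq4-o(1)$. Set $p_i=fx_i$. By \eqref{eq obtuse},
$$d(p_1,p_2)\geq(2-o(1))D .$$
Since both $p_i$ are at distance $(1+o(1))D$ from $y$, one has $d(p_1,p_2)=(2+o(1))D$.

\subsection{A nearer point}

Let $m$ be the midpoint of $[p_1,p_2]$. For every $q\in X$, non-positive curvature gives
\begin{equation}\label{eq midpoint}
d(q,m)^2\leq\tfrac12d(q,p_1)^2+\tfrac12d(q,p_2)^2-\tfrac14d(p_1,p_2)^2 .
\end{equation}
With $q=y$, we get $d(y,m)=o(D)$. Now choose a point $q\in f([x_1,x_2])$ which is at the same distance $tD$ from $p_1$ and $p_2$. By \eqref{eq obtuse}, one has $(1+\kappa)t^2\leq2+o(1)$. Then \eqref{eq midpoint} gives
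$$d(q,m)^2\leq\Big(\frac{1-\kappa}{1+\kappa}+o(1)\Big)D^2 .$$
Thus $d(y,q)<D$ eventually. Since $q\in M$, this is a contradiction. \hfill$\Box$

\section{Counting the nearest points}\label{sec few}
\begin{quote}
We prove Proposition \ref{prop few}. Seen from a remote point, most branches of $M$ only move away, and can be discarded.
\end{quote}

For $x\in Y$, $\eta\in\FF$ and $A\geq1$, we say that a point $\xi\in\partial_\infty Y$ is {\it $A$-opposite to $\eta$ at $x$} if the flags $\partial f(\xi)$ and $\eta$ are opposite and if the flat that joins them meets $B(fx,A)$.

\subsection{Discarding a ray}

\begin{lemma}\label{lem escape}
For every $A$ there is $C_A$ with the following property. Let $y_0\in V(fx,\eta)$ with $D:=d(y_0,M)\geq C_A$, and let $\xi$ be $A$-opposite to $\eta$ at $x$. Then, for every $x'\in[x,\xi)$,
$$u_{fx}\leq u_{fx'}+C_A\quad\mbox{on }B(y_0,\eps D).$$
\end{lemma}

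\begin{proof}
Set $p=fx$ and $p'=fx'$. Let $q$ be a point of the flat with $d(p,q)\leq A$. There is a point $q_0\in V(q,\eta)$ within distance $A$ of $y_0$. By Proposition \ref{prop klp}.$b$, there is a point $q'\in V(q,\partial f(\xi))$ within distance $A+C$ of $p'$. We can write $\log_qq'=v$ and $\log_qq_0=-w$, where $v=\vd(q,q')$ and $w\in\ga^+$. By \eqref{eq acute},
$$\langle v,w/|w|\rangle\geq\kappa|v|-O_A(1).$$
Let $y\in B(y_0,\eps D)$ and $z=\log_qy$. As $|w|\geq D-2A$, one has for $D$ large $|z+w|\leq\eps D+A\leq2\eps|w|$. Hence the unit vectors $z/|z|$ and $-w/|w|$ are within distance $4\eps$, and
$$d(y,q')\geq|z-v|\geq|z|-\langle v,z/|z|\rangle\geq d(y,q)+(\kappa-4\eps)|v|-O_A(1).$$
Since $\kappa\geq5\eps$, this gives $d_{p'}(y)\geq d_p(y)+\eps\,d(p,p')-O_A(1)$. We conclude with the bound $b_{p'}(y)\geq b_p(y)-d(p,p')$.
\end{proof}

\subsection{The remaining rays}

The next lemma is the only place where general position is used.

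\begin{lemma}\label{lem branching}
For every $\beta>0$ there is $A$ with the following property. For all $x\in Y$ and $\eta\in\FF$, one can find an integer $1\leq\ell\leq A$ and at most $e^{\beta\ell}-1$ unit balls of $Y$ that contain the point at distance $\ell+1$ from $x$ on each ray $[x,\xi)$ for which $\xi$ is not $A$-opposite to $\eta$ at $x$.
\end{lemma}

\begin{proof}
Assume that, for each integer $A=k$, the statement fails at some pair $(x_k,\eta_k)$. Let $\mathcal B_k$ be the set of points which are not $k$-opposite to $\eta_k$ at $x_k$. We claim that, along a subsequence, $\mathcal B_k$ splits into a fixed number $N$ of classes, in such a way that the distance from $x_k$ to the lines joining two points of the same class tends uniformly to infinity.

This claim is enough. Indeed, choose $\ell\geq1$ with $N\leq e^{\beta\ell}-1$. For $k$ large, the rays from $x_k$ to one class stay within distance $1$ of each other up to time $\ell+1$, which contradicts the choice of $(x_k,\eta_k)$.

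{\bf First case } $X$ is a product. For $\xi\in\mathcal B_k$, there is an index $i$ such that the $i$-th coordinates of $\partial f(\xi)$ and $\eta_k$ are equal, or are joined by a line at distance at least $k/\sqrt r$ from the $i$-th coordinate of $fx_k$. This defines $r$ classes. Let $\xi\neq\xi'$ be in the same class. Since ideal triangles in $X_i$ are thin, the flat joining $\partial f(\xi)$ and $\partial f(\xi')$ is at distance at least $k/\sqrt r-C$ from $fx_k$. The claim follows from Proposition \ref{prop klp}.$c$.

{\bf Second case } $X$ is symmetric. Choose $g_k\in G$ with $g_kfx_k=o$. Along a subsequence, $g_k\Lambda$ converges to a blow-up $\Lambda'$ and $g_k\eta_k$ converges to a flag $\eta$. Let $\zeta_1,\dots,\zeta_N$ be the points of $\Lambda'$ which are not opposite to $\eta$. Being opposite is an open condition, and the flat depends continuously on the pair of flags. Therefore the sets $g_k\partial f(\mathcal B_k)$ accumulate only at the points $\zeta_j$. We split $\mathcal B_k$ according to the nearest $\zeta_j$.

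For $\xi_k\neq\xi_k'$ in the same class, the flat joining $g_k\partial f(\xi_k)$ and $g_k\partial f(\xi'_k)$ leaves every compact set, since otherwise $\zeta_j$ would be opposite to itself. The claim follows again from Proposition \ref{prop klp}.$c$.
\end{proof}

\subsection{Proof of Proposition \ref{prop few}}

Let $\beta'=\beta/(6c)$, and let $A$ be given by Lemma \ref{lem branching} for $\beta'$. For each $x\in Y$, choose a flag $\eta(x)$ such that $y_0\in V(fx,\eta(x))$. Lemma \ref{lem branching} provides an integer $\ell(x)$ and a family of unit balls, whose centers we call the {\it children} of $x$.

A {\it chain} is a sequence $x_0,\dots,x_j$, with $j\geq0$, in which each term is a child of the previous one. Its {\it length} is $\ell(x_0)+\dots+\ell(x_{j-1})$. At most $e^{\beta't}$ chains of length at most $t$ start from a given point. This follows by induction from the inequality
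$$1+(e^{\beta'\ell}-1)\,e^{\beta'(t-\ell)}\leq e^{\beta't}\qquad(t\geq\ell).$$
Choose $x_0$ with $d(y_0,fx_0)=D$. Let $W$ be the image under $f$ of the set of endpoints of the chains of length at most $6cD$ that start from $x_0$. It has at most $e^{\beta D}$ elements.

Let $y\in B(y_0,\eps D)$, and choose $x'\in Y$ with $u_{fx'}(y)=U(y)$. Then $d(fx_0,fx')\leq5D$, so that $d(x_0,x')\leq6cD$ for $D$ large. We build a chain from $x_0$ towards $x'$. Assume that $x_j$ is constructed.

-- If $d(x_j,x')\leq A+1$, we stop.

-- Otherwise, let $\xi$ be the endpoint of the ray from $x_j$ through $x'$. If $\xi$ is $A$-opposite to $\eta(x_j)$ at $x_j$, we stop.

-- Otherwise, $x_j$ has a child $x_{j+1}$ such that $d(x_{j+1},x')\leq d(x_j,x')-\ell(x_j)$.

This chain has length at most $d(x_0,x')$, so it stops at a point $x_j$ with $fx_j\in W$. One has $u_{fx_j}(y)\leq u_{fx'}(y)+O_A(1)$. In the first case this is because $u_p$ is Lipschitz in $p$, and in the second case this is Lemma \ref{lem escape}. \hfill$\Box$

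\medskip
The proof of Theorem \ref{th morse} is now complete.

\section{The asymptotic Plateau problem}\label{sec plateau}
\begin{quote}
We prove Theorem \ref{th plateau} by solving Plateau problems over larger and larger balls $B_k=B(0,k)$ of $Y$. Theorem \ref{th morse} keeps the solutions near $M$.
\end{quote}

\subsection{A coarse inverse}

Let $R'\geq1$ be given by Theorem \ref{th morse} for $R=1$, and let $\Omega=\{d(\cdot,M)<R'+1\}$. There is a smooth map $\pi:\Omega\to Y$ such that
\begin{equation}\label{eq inverse}
d(f\pi y,y)\leq C\quad\mbox{and}\quad d(\pi fx,x)\leq C\qquad(y\in\Omega,\ x\in Y).
\end{equation}
Indeed, let $(x_i)$ be a maximal $1$-separated subset of $Y$, and let $\chi\geq0$ be a smooth compactly supported function equal to $1$ on a large enough interval $[0,C]$. We define $\pi(y)$ as the center of mass of the points $x_i$ with weights $\chi(d(y,fx_i))$. The points with non-zero weight are bounded in number and in diameter. When $Y=\DD$, it follows that the first two covariant derivatives of $\pi$ are bounded.

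\subsection{Area-minimizing cycles}

\begin{proof}[Proof of Theorem \ref{th plateau}.$a$]
We use the existence and compactness theorems for minimizing chains mod $2$, see \cite{Fed69}. Let $T_k$ be a compactly supported chain mod $2$ of least mass with boundary $f_*\partial B_k$. By Theorem \ref{th morse}, its support lies within distance $R'$ of $M$.

By \eqref{eq inverse}, the geodesic homotopy between $\partial B_k$ and $(\pi f)_*\partial B_k$ is a chain $H_k$ supported outside $B_{k-C}$. The sum $\pi_*T_k+H_k+B_k$ is a compactly supported $n$-cycle of $Y\simeq\RR^n$, so it vanishes. Hence $\pi({\rm spt}\,T_k)$ contains $B_{k-C}$, and ${\rm spt}\,T_k$ passes within distance $C$ of each point of $f(B_{k-C})$.

A minimizing chain mod $2$ with no boundary in a given ball has an a priori mass bound in each smaller ball: see Morgan \cite{Morg}, and \cite[Proposition 4.4]{CHR} for Hadamard manifolds. Thus a subsequence of $(T_k)$ converges to a locally area-minimizing cycle $T$. By the monotonicity formula, the supports converge locally in the Hausdorff sense. Therefore ${\rm spt}\,T$ is at finite Hausdorff distance from $M$.
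\end{proof}

\subsection{A Lipschitz bound for minimal disks}

In the rest of this chapter, $Y=\DD$ and $r\leq2$. If $\dim X=2$, the uniformization of $X$ is bi-Lipschitz and answers the question, see \cite[\S2]{BH22}. We thus assume that $\dim X\geq3$, and we choose a smooth embedding $\gamma_k:\partial B_k\to X$ within distance $1$ of $f$.

Morrey's theorem \cite{Morr} provides a least area disk $h_k:\overline\DD\to X$ spanning this Jordan curve. The map $h_k$ is continuous, it is harmonic and weakly conformal on $\DD$, and $h_k|_{\Sone}=\gamma_k\circ\varphi_k$ for a homeomorphism $\varphi_k:\Sone\to\partial B_k$. By Theorem \ref{th morse}, its image lies within distance $R'$ of $M$. We set $g_k=\pi\circ h_k$.

\begin{lemma}\label{lem lipschitz}
The maps $h_k$, and hence the maps $g_k$, are uniformly Lipschitz for the hyperbolic metric.
\end{lemma}

\begin{proof}
A closed curve $\gamma$ of length $L$ in $\Omega$ bounds a disk of area at most $CL$. To see this, fill $\pi\gamma$ in $\DD$ by a geodesic cone, whose area is at most the length of $\pi\gamma$. Then apply $f$, and add the geodesic homotopy from $f\pi\gamma$ to $\gamma$.

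We now use the length-area method of Ahlfors. Write $e(z)|dz|^2$ for the metric induced by $h_k$. Let $A(s)$ be the area of $\{|z|\leq s\}$ and $L(s)$ the length of its boundary. Since $h_k$ has least area,
$$A(s)^2\leq C^2L(s)^2\leq2\pi C^2s\,A'(s).$$
Integrating $A'/A^2$ between $1/2$ and $1$ bounds $A(1/2)$. The function $e$ is subharmonic by the Bochner formula, so $e(0)$ is bounded too. The same bound holds after precomposing $h_k$ with any isometry of $\DD$.
\end{proof}

\subsection{The images of geodesics}

\begin{lemma}\label{lem geodesic}
For all $k$ and all $a\neq b$ in $\Sone$, the map $g_k$ sends the line $(a,b)$ within distance $C$ of the complete geodesic through $\varphi_k(a)$ and $\varphi_k(b)$.
\end{lemma}

\begin{proof}
Let $Q$ be one of the two closed half-planes bounded by this last geodesic, and let $I=\varphi_k^{-1}(Q)$, which is an arc with endpoints $a,b$. It suffices to bound $d(g_k(z),Q)$ for $z\in(a,b)$.

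Let ${\rm pr}$ be the nearest point projection onto $Q$. On $\Omega$, we set
$$F=f\circ{\rm pr}\circ\pi,\qquad\ell(y)=d(\pi y,Q),\qquad w(y)=d(y,F(y)).$$
By \eqref{eq inverse}, one has $\ell/C-C\leq w\leq C\ell+C$. Where $\ell\geq1$, the first two covariant derivatives of $F$ are $O(e^{-\ell})$, since this holds for ${\rm pr}$, as one sees in Fermi coordinates. On $X\times X$, the gradient and the Hessian of $d^2$ are $O(1+d)$, and its Hessian in the first variable is at least $2$. Therefore
$$\Hess w^2\geq2-C(1+\ell)\,e^{-\ell}\quad\mbox{where }\ell\geq1 .$$
Thus $w^2$ is convex where it is large. Moreover $w\circ h_k\leq C$ on $I$. Set $w_k=w\circ h_k$. We have found a constant $C_2$, independent of $k$ and $Q$, such that $\max(w_k^2-C_2,0)$ is continuous on $\overline\DD$, is subharmonic on $\DD$, and vanishes on $I$. By Lemma \ref{lem lipschitz}, the functions $w_k$ are uniformly Lipschitz.

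Let $H$ be the half-plane bounded by $(a,b)$ and $I$. Let $z_s\in H$ be the point at distance $s\geq1$ from $z$ on the perpendicular to $(a,b)$. Parametrize $(a,b)$ by the arclength $t$ from $z$. Mapping $H$ conformally onto a strip of width $\pi/2$, one sees that the harmonic measure of $H$ at $z_s$ has density at most $Ce^{-s}e^{-2|t|}$ on $(a,b)$. Hence
$$w_k(z_s)^2\leq C_2+Ce^{-s}\int_\RR(w_k(z)+C|t|)^2e^{-2|t|}\,dt .$$
For a fixed large $s$, this gives $w_k(z_s)\leq w_k(z)/2+C$. Since $w_k(z)\leq w_k(z_s)+Cs$, we conclude that $w_k(z)$ is bounded.
\end{proof}

\subsection{Convergence of the minimal disks}

\begin{proof}[Proof of Theorem \ref{th plateau}.$b$]
Let $\bar\varphi_k:\Sone\to\Sone$ be the radial projection of $\varphi_k$. Precomposing $h_k$ with an isometry, we may assume that $\bar\varphi_k$ fixes the cube roots of unity. The geodesic through two points of $\partial B_k$ converges to the line $(\xi,\xi')$ if these points tend to distinct limits $\xi,\xi'$. It leaves every compact set if they have the same limit. Lemmas \ref{lem lipschitz} and \ref{lem geodesic} therefore imply the following.

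\medskip
$(*)$ {\it Let $z_k$ be the center of an ideal triangle whose vertices have images under $\bar\varphi_k$ that converge to three distinct points. Then $g_k(z_k)$ is bounded. If moreover the lines $(a_k,b_k)$ are within bounded distance of $z_k$, then $\bar\varphi_k(a_k)$ and $\bar\varphi_k(b_k)$ do not converge to the same limit.}

\medskip
{\bf First step } A subsequence of $(\bar\varphi_k)$ converges to a homeomorphism.

Applying $(*)$ to the cube roots of unity shows that $g_k(0)$ is bounded, and that the maps $\psi_k=\bar\varphi_k^{-1}$ are equicontinuous. Let $\psi$ be a uniform limit of a subsequence. It is a monotone map of degree one.

Assume that a fiber $J=\psi^{-1}(\zeta)$ is a non-trivial arc $[\xi_1,\xi_2]$, and choose $\xi_3\notin J$. The arcs $\psi_k(J)$ shrink to $\zeta$. Let $[a_k,b_k]$ be the arc of the same length which is adjacent to $\psi_k(J)$ at $a_k=\psi_k(\xi_2)$. The line $(a_k,b_k)$ is within bounded distance of the center of the triangle with vertices $\psi_k(\xi_i)$. For $k$ large, the point $\bar\varphi_k(b_k)$ lies in the arc $[\xi_2,\xi_3]$ that avoids $\xi_1$, and its limit points belong to $J$. Hence it converges to $\xi_2=\bar\varphi_k(a_k)$, which contradicts $(*)$.

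Thus $\psi$ is a homeomorphism, and $\bar\varphi_k$ converges uniformly to $\varphi=\psi^{-1}$.

\medskip
{\bf Second step } The limit map is quasi-isometric.

The harmonic maps $h_k$ are uniformly Lipschitz and $h_k(0)$ is bounded. By elliptic regularity, a subsequence converges smoothly on compact sets to a weakly conformal harmonic map $h:\DD\to\Omega$. By \eqref{eq inverse}, $h$ is within bounded distance of $f\circ g$, where $g=\pi\circ h$. By Lemma \ref{lem geodesic}, $g$ sends each line $(a,b)$ within distance $C$ of $(\varphi(a),\varphi(b))$. It therefore sends the center of each ideal triangle within bounded distance of the center of the image triangle.

Use upper half-plane coordinates in which $\varphi(\infty)=\infty$. The centers of the triangles $(x-t,x,\infty)$ and $(x,x+t,\infty)$ are within bounded distance. Since $g$ is Lipschitz, so are the centers of their images. Comparing their heights shows that $\varphi(x+t)-\varphi(x)$ and $\varphi(x)-\varphi(x-t)$ are uniformly comparable. Hence $\varphi$ is quasi-symmetric, and it is the boundary map of a quasi-isometry $g'$ of $\DD$. The map $g'$ also sends centers close to centers, and every point of $\DD$ is a center. Thus $g$ is within bounded distance of $g'$, and is a quasi-isometry.
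\end{proof}

\section{Positive quasicircles}\label{sec positive}
\begin{quote}
We check that, in any rank, a positive quasicircle is the boundary map of a regular map in general position. Corollary \ref{cor positive} then follows from Theorem \ref{th plateau}.$b$.
\end{quote}

\subsection{Total positivity}

Let $G$ be split. Given opposite flags $\eta_0,\eta_\infty$, a {\it pinning} is a choice of parametrizations $x_i,y_i:\RR\to G$ of the simple root subgroups, where $x_i$ fixes $\eta_0$ and $y_i$ fixes $\eta_\infty$, coming from homomorphisms ${\rm SL}(2,\RR)\to G$. Let $(i_1,\dots,i_m)$ be a reduced word for the longest element of the Weyl group. The products
\begin{equation}\label{eq lusztig}
u=y_{i_1}(a_1)\cdots y_{i_m}(a_m),\qquad a_j>0,
\end{equation}
form a semigroup $N_{>0}$. The sums $t_i(u)=\sum_{i_j=i}a_j$ are restrictions of characters of the unipotent group generated by the $y_i$.

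The set $N_{>0}\,\eta_0$ is called a {\it diamond} with vertices $(\eta_0,\eta_\infty)$. There are finitely many diamonds with given vertices. Each of them is a connected component of the set of flags opposite to both vertices \cite{Lus}. Its points are opposite to all the flags of the flat joining the vertices, because the relevant generalized minors are positive \cite{BZ}.

A cyclically ordered quadruple of flags is {\it positive} if, for some pinning, it reads $(\eta_0,u\eta_0,uu'\eta_0,\eta_\infty)$ with $u,u'\in N_{>0}$. This notion is invariant under dihedral permutations \cite{FG}. A continuous map $\phi:\Sone\to\FF$ is {\it positive} if it sends cyclically ordered quadruples to positive ones. It is a {\it positive quasicircle} if, in addition, the images of the M\"obius transforms of $(0,1,2,\infty)$ stay in a compact set of positive quadruples modulo $G$. Limit curves of Hitchin representations are examples.

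\begin{lemma}\label{lem extension}
A positive quasicircle $\phi$ is the boundary map of a regular map $f:\DD\to X$.
\end{lemma}

\begin{proof}
Let $a,b,c$ be distinct points of $\Sone$. There is a unique pinning of $(\phi(a),\phi(c))$ such that $\phi(b)=u\,\phi(a)$, with $u\in N_{>0}$ and all $t_i(u)=1$. This pinning defines a Cartan involution, hence a point $p(a,b,c)$ on the flat joining $\phi(a)$ and $\phi(c)$. This point depends continuously and equivariantly on the three flags. Let $z(a,b,c)\in\DD$ be the projection of $b$ on the line $(a,c)$.

Take coordinates where $a=0$, $b=1$ and $c=\infty$, and write $\phi(s)=u_s\phi(0)$ for $s>0$. Up to a common sign, the simple roots take the values $\log t_i(u_s)$ at the point $p(0,s,\infty)$ of the flat. By positivity, $t_i(u_s)$ increases with $s$. By the compactness assumption, $t_i(u_{2s})/t_i(u_s)$ stays in a fixed compact subset of $]1,\infty[$. Hence the map $z(0,s,\infty)\mapsto p(0,s,\infty)$ satisfies the two inequalities defining regular maps, with uniform constants, and its ends go to $\phi(0)$ and $\phi(\infty)$.

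By compactness again, permuting $a,b,c$ moves $p(a,b,c)$ by a bounded amount. Two triples whose points $z$ are within distance $1$ are related by a bounded number of permutations and of continuous moves of the middle point that displace $z$ by at most $1$. So their points $p$ are within bounded distance. Choose one triple for each $z\in\DD$ and set $f(z)=p(a,b,c)$. Along each line, $f$ is uniformly close to the map above. Thus $f$ is regular and $\partial f=\phi$.
\end{proof}

\subsection{General position}

The finiteness proven below is related, for ${\rm SL}(d,\RR)$, to the bounds of Saldanha, Shapiro and Shapiro \cite{SSS}.

\begin{lemma}\label{lem diamond}
Let $\eta$ be a flag. In a diamond with vertices $(\eta_0,\eta_\infty)$, all the flags close enough to $\eta_0$ are opposite to $\eta$.
\end{lemma}

\begin{proof}
By the Bruhat decomposition, there is a product $v$ of elements $x_i(t)$, with $t\in\RR$, such that $v\eta$ is a flag of the flat joining $\eta_0$ and $\eta_\infty$. The whole diamond is opposite to $v\eta$. So it suffices to show that each $x_i(t)$ preserves the germ of the diamond at $\eta_0$.

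Looking at the characters $t_i$ shows that $u\eta_0$ is close to $\eta_0$ exactly when all the parameters $a_j$ in \eqref{eq lusztig} are small. The element $x_i(t)$ commutes with $y_j(a)$ for $j\neq i$, and
$$x_i(t)\,y_i(a)=y_i\Big(\frac a{1+ta}\Big)\,\alpha_i^\vee(1+ta)\,x_i\Big(\frac t{1+ta}\Big).$$
In the product $x_i(t)u$, we move $x_i$ and the torus elements to the right, where they fix $\eta_0$. When the $a_j$ are small, this multiplies each of them by a factor close to $1$.
\end{proof}

\begin{prop}\label{prop general}
A regular map $f:\DD\to X$ whose boundary map is positive is in general position.
\end{prop}

\begin{proof}
Let $\Lambda'=\lim g_k\Lambda$ be a blow-up. Choose isometries $\gamma_k$ of $\DD$ such that $f_k=g_k\circ f\circ\gamma_k$ sends $0$ to $o$. These maps are uniformly Lipschitz, so a subsequence converges to a regular map $f_\infty$. If $\xi_k\to\xi$ and $\partial f_k(\xi_k)\to\zeta$, Proposition \ref{prop klp}.$b$ shows that $f_\infty([0,\xi))$ lies within bounded distance of $V(o,\zeta)$. By regularity, this forces $\zeta=\partial f_\infty(\xi)$. Thus $\partial f_k$ converges uniformly to $\phi:=\partial f_\infty$, and $\Lambda'=\phi(\Sone)$.

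Let $I$ be an open arc with endpoints $a\neq b$. By positivity, $\partial f_k(I)$ lies in a diamond with vertices $(\partial f_k(a),\partial f_k(b))$. These vertices converge to the opposite flags $\phi(a)$ and $\phi(b)$. Hence $\phi(I)$ lies in the closure of a diamond with vertices $(\phi(a),\phi(b))$. By Proposition \ref{prop klp}.$c$, the points of $\phi(I)$ are opposite to both vertices, so they lie in the diamond itself.

Let $\eta$ be a flag. The set of points $a\in\Sone$ for which $\phi(a)$ is not opposite to $\eta$ is closed. By Lemma \ref{lem diamond}, applied on both sides of $a$, it is discrete. It is therefore finite.
\end{proof}

\end{document}
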